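# The Doi–Edwards law for a Brownian needle among Poisson obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Brownian needle of zero thickness moves in $\mathbb R^d$, $d\ge2$, and is reflected by a frozen Poisson family of obstacles of codimension two: points in the plane, other needles in space. The tube model of Doi and Edwards predicts that at high density $n$ its rotational diffusion coefficient is of order $n^{-2}$. We prove this with exact asymptotics. On the time scale $n^2$ the needle converges to a diffusion which slides along its axis while its direction performs a spherical Brownian motion. The constant is given by a variational problem for a Poisson hyperplane process. In the plane, the same constant governs the long-time winding of the needle.

## 1. Introduction and notation

In the 1970s Doi [5] and Doi and Edwards [6] proposed that a thin rod of unit length, entangled with $n$ other rods per unit volume, is confined to a tube of width of order $1/n$. The rod slides freely, and after travelling its own length it lies in a new tube, tilted by an angle of order $1/n$. Its rotational diffusion coefficient should therefore decay like $n^{-2}$, and on large scales it should move like a free rod with modified coefficients. We prove both predictions for the *needle Lorentz model*, in which the surrounding rods are frozen.

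Fix $d\ge2$ and $b>0$, and put $m=d-1$. Points of $\mathbb R^d$ are written $(t,\eta)\in\mathbb R\times\mathbb R^m$, and $e=(1,0)$. The obstacles form a stationary isotropic Poisson process $\omega$, of intensity $n$, of closed $(d-2)$-dimensional discs of radius $b$. They are points if $d=2$ and segments if $d=3$. Let $v$ be the $(d-2)$-volume of an obstacle ($v=1$ if $d=2$), let $\Gamma$ be a uniform $(d-2)$-dimensional subspace, and set
$$\lambda=n\,v\,\mathbf E[\operatorname{dist}(e,\Gamma)].$$
Thus $\lambda=n$ if $d=2$ and $\lambda=\pi bn/2$ if $d=3$.

A point $z=(x,u)$ of $M=\mathbb R^d\times S^{d-1}$ represents the needle $x+[-\frac12,\frac12]u$. The needles which meet no obstacle form an open set $O\subset M$ of full measure. Given $D_\parallel,D_\perp,D_r>0$, we give $M$ the Riemannian metric for which
$$|\nabla F|^2=D_\parallel(u\cdot\nabla_xF)^2+D_\perp|\nabla_xF-(u\cdot\nabla_xF)u|^2+D_r|\nabla_uF|^2 .$$
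The *reflected Brownian needle* $Z_t=(X_t,U_t)$ is the process whose semigroup $P_t$ on $L^2(M,dz)$ is associated with the form $\int_O|\nabla F|^2dz$ on $H^1(O)$. As for reflecting Brownian motion in a general domain [4], it is constructed on a regular representation of the form [9, Appendix A.4] and projected to $M$. It has continuous paths, and it is conservative because the volume growth is polynomial. All initial laws will be absolutely continuous and independent of $\omega$.

**Theorem 1.** *There is a constant $A=A_d\in(0,\infty)$, depending only on $d$, with the following property. Let $(X_0/\lambda,U_0)$ have a fixed density $\varrho$. As $n\to\infty$, the conditional law given $\omega$ of*
$$\big(\lambda^{-1}X_{\lambda^2t},\,U_{\lambda^2t}\big)_{t\ge0}$$
*converges weakly on $C([0,\infty),M)$, in probability, to the law of the diffusion with initial density $\varrho$ and generator*
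$$D_\parallel\big((u\cdot\nabla_x)^2+A\,\Delta_u\big).$$

The constant is defined in (4.1). The limit does not involve $D_\perp$ or $D_r$. For example, for $d=3$ and obstacles of unit length,
$$\mathbf E[U_0\cdot U_{n^2t}]\to\exp(-32A_3D_\parallel t/\pi^2).$$
In the plane one can also let $t\to\infty$ first.

**Theorem 2.** *Let $d=2$ and let $\Theta_t$ be a continuous determination of the angle of $U_t$. For large $n$ the limit $D_{\rm rot}(n)=\lim_{t\to\infty}\mathbf E(\Theta_t-\Theta_0)^2/(2t)$ exists, the expectation being over obstacles and paths, and*
$$\lim_{n\to\infty}n^2D_{\rm rot}(n)=A_2D_\parallel .$$

The law in Theorem 2 was observed in simulations by Höfling, Munk, Frey and Franosch [11]. The description by an effective free needle was tested numerically in [16] for $d=2$ and in [12, 13] for $d=3$. The theoretical derivations of tube confinement in [18, 20] use closure approximations, and the expansion in [2] is formal and concerns low densities. Invariance principles are known for a point particle reflected in a fixed random medium [17, 19]. For the needle we know of no published proof even of the order $n^{-2}$.

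Hall [10] showed that the holes of a Boolean model of high intensity look like cells of a Poisson hyperplane process. Calka, Michel and Paroux [3] refined this for discs, using a change of variables which couples the two models exactly. Section 3 uses a coupling of that kind in the space of needles. We also use Mosco's variational convergence [15], a blow-up argument in the spirit of [7], and the sublinearity of correctors, as on percolation clusters [1, 14]. The collapse of the fast variables is akin to the averaging on graphs in [8].

Section 2 bounds the increments of a function by its energy, uniformly in the density. Section 3 contains the coupling and a first family of test functions. In Section 4 we define $A$ and prove that the energies converge. The two theorems are deduced in Section 5.

By a change of time we take $D_\parallel=1$. We write $\varepsilon=1/\lambda$ and assume $\varepsilon$ small. Constants $c,C$ never depend on $\varepsilon$.

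## 2. Estimates on the cost of small displacements

A small rotation of the needle may be blocked. However, the needle can slide until it finds room, move there, and come back. To quantify this we use the following notation.

- $G$ is the unimodular group of rigid motions $g=(x,r)$, $r\in SO(d)$. It acts isometrically on $M$. With $o=(0,e)$, functions on $M$ are lifted to $G$ by $g\mapsto go$, and this map sends the Haar measure $dg$ to $dz$.
- $\mathcal H$ is the space of random functions $F\in H^1(O)$ with $\mathbf E\|F\|_{H^1}^2<\infty$. We put $\|\nabla F\|^2=\mathbf E\int_O|\nabla F|^2dz$ and $\Delta_hF(g)=F(gh)-F(g)$.
- $\mathsf S_t$ and $\mathsf Y_y$ are the translations by $te$ and $(0,\varepsilon y)$. The rotation $\mathsf R_p$ turns $e$ towards $(0,p)$ by the angle $\varepsilon|p|$.

Let $(h_t)_{t\in[0,1]}$ be a piecewise smooth path from the identity to $h$, and let $l$ be the length of $t\mapsto h_to$. Call it *free at $g$* if $gh_to\in O$ for all $t$. Then
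$$\|\mathbf 1_{\rm free}\,\Delta_hF\|_{L^2(\Omega\times G)}\le l\,\|\nabla F\|. \tag{2.1}$$
For $F$ smooth in $O$ this follows by integrating along the path and using the right invariance of $dg$. Such functions are dense in $H^1(O)$. A fixed line almost surely meets no obstacle, so sliding is almost surely free.

**Proposition 3.** *For $h=\mathsf S_t\mathsf Y_y\mathsf R_p$, $F\in\mathcal H$ and every Borel set $B\subset G$ of finite measure,*
$$\|\Delta_hF\|_{L^{3/2}(\Omega\times B)}\le C(1+|t|+|y|+|p|)\,|B|^{1/6}\,\|\nabla F\| .$$

*Proof.* By homogeneity it suffices to treat $\|\nabla F\|\le1$. For $1\le q\le2$ put
$$N_q(h)=\sup_B|B|^{1/2-1/q}\|\Delta_hF\|_{L^q(\Omega\times B)}.$$
This is nondecreasing in $q$, and $N_q(hh')\le N_q(h)+N_q(h')$. By (2.1), $N_2(\mathsf S_t)\le|t|$.

Let $h$ be $\mathsf Y_y$ or $\mathsf R_p$, with $|y|,|p|\le1$, performed along its one-parameter subgroup. The needle $o$ then sweeps a planar subset of the unit ball of area at most $\varepsilon$. The mean number of obstacles meeting this set is at most $nv\varepsilon\le C$, so the move is free at a given $g$ with probability at least $c$.

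Let $L=2b+3$. The events that the move is free at $g\mathsf S_{kL}$, $k\ge0$, involve disjoint sets of obstacles and are independent. Hence the first such index equals $k$ with probability at most $(1-c)^k$. On that event write
$$h=\mathsf S_{kL}\,h\,T_k,\qquad T_k=h^{-1}\mathsf S_{-kL}h.$$
By (2.1) and Hölder's inequality, for $q<q'\le2$,
$$N_q(h)\le\sum_{k\ge0}(1-c)^{k(1/q-1/q')}\big(kL+C+N_{q'}(T_k)\big). \tag{2.2}$$

If $h=\mathsf Y_y$, then $T_k=\mathsf S_{-kL}$, and (2.2) with $q'=2$ gives $N_{7/4}(h)\le C$. By subadditivity, $N_{7/4}(\mathsf S_t\mathsf Y_y)\le C(1+|t|+|y|)$ for all $t,y$.

If $h=\mathsf R_p$, then $T_k=\mathsf S_t\mathsf Y_y$ with $|t|,|y|\le kL$. Now (2.2) with $q'=7/4$ gives $N_{3/2}(h)\le C$. Subadditivity completes the proof. ∎

Both (2.1) and Proposition 3 are unchanged if $dg$ is multiplied by a constant.

## 3. Coupling with a Poisson hyperplane process

### 3.1. The limiting geometry

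Let $\mathbb H=\mathbb R\times\mathbb R^m\times\mathbb R^m$, with points $\xi=(s,\ell)$, $\ell=(a,p)$. The affine maps $T_\xi(t,\eta)=(t+s,\eta+a+(t+s)p)$ compose according to the Heisenberg group law
$$\xi\xi'=(s+s',\ a+a'-sp',\ p+p').$$
We use the boxes $Q_R=\{|s|\le R,\ |a|\le R^2,\ |p|\le R\}$.

Put $g_\varepsilon(\xi)=\mathsf S_s\mathsf Y_{a+sp}\mathsf R_{p'}$, where $p'$ has the direction of $p$ and $\varepsilon|p'|=\arctan(\varepsilon|p|)$. Then $\zeta_\varepsilon(\xi)=g_\varepsilon(\xi)o$ is the needle on the line $\{(t,\varepsilon(a+tp))\}$ whose centre is at $t=s$. In this chart
$$dz=\varepsilon^{2m}(1+\varepsilon^2|p|^2)^{-d/2}d\xi.$$
With $\delta_\varepsilon(t,\eta)=(t,\varepsilon\eta)$, expanding the rotation gives
$$\delta_\varepsilon^{-1}g_\varepsilon(\xi)\delta_\varepsilon\to T_\xi. \tag{3.1}$$
Hence, locally uniformly,
$$g_\varepsilon(\xi)^{\pm1}\zeta_\varepsilon(\xi')=\zeta_\varepsilon\big(\xi^{\pm1}\xi'+o(1)\big). \tag{3.2}$$

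Let $\Pi=\{(s_i,\nu_i,\rho_i)\}$ be a Poisson process on $\mathbb R\times S^{m-1}\times\mathbb R$ with intensity $ds\,d\nu\,d\rho$, where $d\nu$ is the uniform probability. We identify a point with the flat $\{s_i\}\times\{\langle\eta,\nu_i\rangle=\rho_i\}$. The maps $\theta_\xi\Pi=T_\xi^{-1}\Pi$ preserve the law of $\Pi$.

Each point of $\Pi$ defines a hyperplane $H_i=\{\gamma_i=0\}$ of $\mathbb R^{2m}$, where
$$\gamma_i(\ell)=\langle a+s_ip,\nu_i\rangle-\rho_i .$$
Call $i$ *active at $s$* if $|s-s_i|<\frac12$. The active hyperplanes form a Poisson mosaic $\mathcal M_s$. We write $\mathcal C$ for the open cell of $\mathcal M_0$ containing $0$ (its Crofton cell).

A *tube function* is a locally integrable function $f$ on $\mathbb H$ such that $\partial_sf\in L^2_{\rm loc}$ and, for almost every $s$, the function $f(s,\cdot)$ is almost everywhere constant on each cell of $\mathcal M_s$.

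### 3.2. The coupling

The affine hull of almost every obstacle can be written
$$\{(t,\eta):\ \langle\eta,\nu\rangle=\varepsilon\rho,\quad t-s+\langle\eta,\alpha\rangle=0\},\qquad|\nu|=1,\quad\alpha\perp\nu, \tag{3.3}$$
uniquely up to the sign of $(\nu,\rho)$. The pair $(\pm\nu,\alpha)$ encodes its direction $\Gamma$. Its centre is $(s,\varepsilon\rho\nu)+w$ with $w\in\Gamma$. If $d=2$, then $\alpha=w=0$.

In these coordinates the intensity of $\omega$ is
$$n\varepsilon\operatorname{dist}(e,\Gamma)\,d\Gamma\,ds\,d\rho\,dw,$$
which does not depend on $\varepsilon$. We may therefore draw the parameters once and build $\omega$ from them for every $\varepsilon$. By the definition of $\lambda$, the triples $(s,\nu,\rho)$ of the obstacles with $|w|<b$ form exactly a process $\Pi$ as above. We write $\Pi_g$ for the process obtained in this way from $g^{-1}\omega$.

The line of $\zeta_\varepsilon(s,\ell)$ satisfies the second equation in (3.3) for the obstacle $i$ at $t=t_i^\varepsilon(\ell)$. It meets the affine hull exactly when $\gamma_i^\varepsilon(\ell)=0$. Here
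$$t_i^\varepsilon(\ell)=\frac{s_i-\varepsilon\langle a,\alpha_i\rangle}{1+\varepsilon\langle p,\alpha_i\rangle},\qquad\gamma_i^\varepsilon(\ell)=\langle a+t_i^\varepsilon(\ell)p,\nu_i\rangle-\rho_i .$$
For each $i$, both $t_i^\varepsilon-s_i$ and $\gamma^\varepsilon_i-\gamma_i$ are $O(\varepsilon)$ on bounded sets.

**Proposition 4.** (a) *Let $Q\subset\mathbb H$ be bounded. Choose $r$ such that $|t|,|a+tp|\le r$ whenever $(s,a,p)\in Q$ and $|t-s|\le\frac12$, and let $I=\{i:|s_i|\le r+1,\ |\rho_i|\le r\}$. With probability tending to one, for all $(s,\ell)\in Q$,*
$$\zeta_\varepsilon(s,\ell)\notin O\iff\exists i\in I:\quad\gamma_i^\varepsilon(\ell)=0,\quad|t_i^\varepsilon(\ell)-s|\sqrt{1+\varepsilon^2|p|^2}\le\tfrac12 .$$

(b) *For $\xi\in\mathbb H$ and continuous $\psi\ge0$ of compact support, $\sum_{\Pi_{g_\varepsilon(\xi)}}\psi-\sum_{\theta_\xi\Pi}\psi\to0$ in $L^1$.*

*Proof.* (a) These needles lie in the cylinder $[-r,r]\times B(0,\varepsilon r)$. For a given direction $\Gamma$, the centres of the obstacles meeting the cylinder lie in a bounded part of a slab of width $2\varepsilon r$. Their intensity is thus bounded uniformly in $\Gamma$ and $\varepsilon$. Moreover they satisfy
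$$|\rho|\le r,\qquad|s|\le r+\varepsilon r|\alpha|,\qquad|w|\le b+\varepsilon r(1+|\alpha|).$$
By dominated convergence in $\Gamma$, the mean number of them which are not indexed by $I$ tends to zero.

The set $I$ is finite. For $i\in I$, a point of the affine hull inside the cylinder is within $O(\varepsilon)$ of $(s_i,\varepsilon\rho_i\nu_i)$. Since $|w_i|<b$, it belongs to the obstacle for small $\varepsilon$. This proves (a).

(b) Fix a point $i$ of $\Pi$. The image of its hull under $\delta_\varepsilon^{-1}$ tends to the flat $\{s_i\}\times\{\langle\eta,\nu_i\rangle=\rho_i\}$. By (3.1), its triple in the frame $g_\varepsilon(\xi)$ tends to the corresponding point of $\theta_\xi\Pi$, and its new parameter $|w|$ tends to $|w_i|<b$. Thus the negative part of the difference in (b) tends to zero almost surely, and in $L^1$ by domination. The two sums have the same mean, so the positive part also tends to zero in $L^1$. ∎

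In particular, for every compact set $\mathcal K\subset\mathbb R^{2m}$,
$$\mathbf P\big(\mathcal K\subset\mathcal C,\ \zeta_\varepsilon(\{0\}\times\mathcal K)\not\subset O\big)\to0 . \tag{3.4}$$

### 3.3. Averages over soft cells

The cell of the needle changes abruptly as the needle slides. To obtain functions of finite energy, we average over a soft cell, in which crossing an obstacle is penalised rather than forbidden.

Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Let $N(r)=\#\{i:|s_i|\le1,\ |\rho_i|\le2r\}$. Suppose that, for each $\ell$ in a deterministic set, a random variable $V(\ell)$ dominates a Poisson variable of mean $c|\ell|$. Then, integrating over that set,
$$Y=e^{CN(2)}\int(1+|\ell|)\big(1+N(1+|\ell|)\big)e^{-V(\ell)}d\ell \tag{3.5}$$
has moments of all orders, with bounds depending only on $c$, $C$ and $d$. Indeed $\|e^{-V(\ell)}\|_k\le e^{-c_k|\ell|}$, and one applies the inequalities of Hölder and Minkowski.

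For a function $\Phi$ on $M$, write $\Phi^\varepsilon(x,u)=\Phi(\varepsilon x,u)$.

**Proposition 5.** *Let $\Phi$ be Lipschitz with compact support. There is $F^0\in\mathcal H$, locally Lipschitz in $O$ and supported within distance $C$ of the support of $\Phi^\varepsilon$, such that for all $k\ge1$ and almost all $z$,*
$$\|F^0(z)-\Phi^\varepsilon(z)\|_{L^k(\mathbf P)}+\|\nabla F^0(z)\|_{L^k(\mathbf P)}\le C_k\,\varepsilon\operatorname{Lip}(\Phi).$$

*Proof.* For $z=go$ and an obstacle $K$, let
$$W_K(z)=\chi(2|s|)\,\chi(|\alpha|)\,\chi(|w|/b)\,\chi(\varepsilon|\rho|),$$
where the parameters are those of $g^{-1}K$. This does not depend on the choice of $g$, and it is Lipschitz in $z$, uniformly in $K$. Let $\det_K(x,u)$ be the determinant formed by $u$, a fixed basis of the direction of $K$, and the vector from $x$ to the centre of $K$. Put
$$V(z,z')=\sum_{K\in\omega}W_K(z)\,\mathbf 1\{\textstyle\det_K(z)\det_K(z')<0\}.$$
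With $\kappa(z,z')=\chi\big(100(|x-x'|+|u-u'|)\big)$, define
$$F^0(z)=\frac{\int\Phi^\varepsilon(z')\,\kappa(z,z')\,e^{-V(z,z')}\,dz'}{\int\kappa(z,z')\,e^{-V(z,z')}\,dz'} .$$

If $z\in\operatorname{supp}W_K$ and $\det_K(z)=0$, then the needle $z$ meets $K$. Near a point of $O$, therefore, only the weights $W_K$ vary in the locally finite sum $V$. Hence $F^0$ is locally Lipschitz in $O$.

By invariance it suffices to prove the estimates at $z=o$. Write $z'=\zeta_\varepsilon(s',\ell)$. On the support of $\kappa$ we have $\varepsilon|\ell|\le1/50$ and
$$|\Phi^\varepsilon(z')-\Phi^\varepsilon(o)|\le C\varepsilon(1+|\ell|)\operatorname{Lip}(\Phi).$$
For an obstacle with $|\alpha_i|\le1$, the two determinants have opposite signs exactly when $\gamma_i^\varepsilon(0)\gamma_i^\varepsilon(\ell)<0$. This means that $\rho_i$ lies strictly between $0$ and $\langle a+t_i^\varepsilon(\ell)p,\nu_i\rangle$. It follows that $V+|\nabla_zV|\le CN(|\ell|)$, and that the denominator is at least $c\,\varepsilon^{2m}e^{-CN(1)}$.

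Conversely, $V$ is at least the number of these obstacles with $|s_i|\le\frac14$, $|\alpha_i|\le\frac12$ and $|w_i|\le b/2$. The affine map $s_i\mapsto t_i^\varepsilon(\ell)$ has slope at most $2$, and the image of $[-\frac14,\frac14]$ contains $[-\frac18,\frac18]$. This Poisson number therefore has mean at least
$$c\int\!\!\int_{-1/8}^{1/8}|\langle a+tp,\nu\rangle|\,dt\,d\nu\ \ge\ c'|\ell| .$$

With $Y$ as in (3.5), we obtain $|F^0-\Phi^\varepsilon|\le C\varepsilon\operatorname{Lip}(\Phi)Y$. Since
$$\nabla F^0(z)=\frac{\int(\Phi^\varepsilon(z')-F^0(z))\,\nabla_z(\kappa e^{-V})\,dz'}{\int\kappa e^{-V}dz'},$$
we also obtain $|\nabla F^0|\le C\varepsilon\operatorname{Lip}(\Phi)Y(1+Y)$. ∎

The same construction provides centres for the limiting cells.

**Lemma 6.** *There are random $\mathbb R^m$-valued tube functions $\bar a,\bar p$, with locally bounded $s$-derivatives, such that for $R\ge1$, $k\ge1$ and $\xi\in Q_R$,*
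$$\|\bar p(\xi)-p\|_k+\|\partial_s\bar p(\xi)\|_k+R^{-1}\|\partial_s\bar a(\xi)\|_k\le C_k .$$
*With probability tending to one as $R\to\infty$, $|\bar p-p|+|\bar a-a|/R\le\sqrt R$ on $Q_{2R}$.*

*Proof.* Let $(\bar a,\bar p)(\xi)$ be the barycentre of the measure $e^{-V(\xi,\ell')}d\ell'$, where
$$V(\xi,\ell')=\sum_i\chi(2|s-s_i|)\,\mathbf 1\{\gamma_i(\ell)\gamma_i(\ell')<0\}.$$
It depends on $\ell$ only through its cell in $\mathcal M_s$. Let $V_0(\ell')$ count the indices with $|s_i|\le\frac18$ for which $H_i$ separates $0$ from $\ell'$. This is a Poisson variable of mean at least $c|\ell'|$. For $\xi\in\mathcal U=\{|s|\le\frac18,\ |\ell|\le1\}$,
$$V\ge V_0(\ell')-N(1),\qquad V+|\partial_sV|\le CN(1+|\ell'|).$$
By (3.5), the supremum over $\mathcal U$ of $|\bar a|+|\bar p|+|\partial_s\bar a|+|\partial_s\bar p|$ has moments of all orders.

The construction is equivariant:
$$\bar p(\xi\xi')=p+\bar p(\xi')\circ\theta_\xi,\qquad\bar a(\xi\xi')=a+\big(\bar a(\xi')-s\,\bar p(\xi')\big)\circ\theta_\xi .$$
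This gives the first claim. For the second, cover $Q_{2R}$ by polynomially many sets $\xi\mathcal U$ with $\xi\in Q_{2R}$, and use Markov's inequality. ∎

## 4. Convergence of the energies

### 4.1. The constant $A$

**Definition 7.** A *tube cocycle* is a continuous map $f$ from $\mathbb H$ to the integrable functions of $\Pi$ such that

1. $f(\xi\xi')=f(\xi)+f(\xi')\circ\theta_\xi$;
2. $f(0,\ell)=0$ almost surely on the event $\{\ell\in\mathcal C\}$;
3. $W(f):=\sup_{s\ne0}s^{-2}\,\mathbf E f(s,0,0)^2<\infty$.

The mean of $f$ is a continuous homomorphism from $\mathbb H$ to $\mathbb R$, so $\mathbf Ef(\xi)=\beta_0s+\langle\beta,p\rangle$ for some $\beta_0,\beta$. Define
$$A=\inf\{W(f):\ f\text{ is a tube cocycle with }\mathbf Ef(s,a,p)=p_1\}. \tag{4.1}$$
For the moment $A\in[0,\infty]$, with the convention $0\cdot\infty=0$. Subtracting $\beta_0s$ from $f$ lowers $W$ by $\beta_0^2$. By homogeneity and rotation invariance, every tube cocycle thus satisfies
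$$W(f)\ge\beta_0^2+A|\beta|^2. \tag{4.2}$$

Let $\mu_\varepsilon=\varepsilon^d\,dz$. The map $\Phi\mapsto\Phi^\varepsilon$ embeds $L^2(M)$ isometrically in $L^2(\mathbf P\otimes\mu_\varepsilon)$, and we use it as an identification. Put
$$\mathcal E_\varepsilon(F)=\varepsilon^{-2}\,\mathbf E\int_O|\nabla F|^2d\mu_\varepsilon,\qquad\mathcal E_0(\Phi)=\int_M\big((u\cdot\nabla_x\Phi)^2+A|\nabla_u\Phi|^2\big)dz .$$
The derivatives in $\mathcal E_0$ are distributional, and the value $+\infty$ is allowed.

### 4.2. The lower bound

We first extract a cocycle from any sequence of bounded energy.

**Lemma 8.** *Let $\mu_\varepsilon'$ be positive multiples of $dg$, and let $F_\varepsilon\in\mathcal H$ be such that $\varepsilon^{-2}\mathbf E\int|\nabla F_\varepsilon|^2d\mu'_\varepsilon$ is bounded. Let $\varphi_\varepsilon$ be probability densities for $\mu_\varepsilon'$, with $\|\varphi_\varepsilon\|_\infty$ and $\mu'_\varepsilon(\varphi_\varepsilon>0)$ bounded. Assume that, locally uniformly in $\xi$,*
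$$\|\varphi_\varepsilon(\,\cdot\,g_\varepsilon(\xi)^{-1})-\varphi_\varepsilon\|_\infty\to0 . \tag{4.3}$$
*Write $\mathbf E_\varepsilon$ for the expectation under $\mathbf P\otimes\varphi_\varepsilon\mu'_\varepsilon$, and $f_\varepsilon(\xi)=\varepsilon^{-1}\Delta_{g_\varepsilon(\xi)}F_\varepsilon$. If $\mathbf E_\varepsilon f_\varepsilon(s,0,0)\to\beta_0s$ and $\mathbf E_\varepsilon f_\varepsilon(0,0,p)\to\langle\beta,p\rangle$ for all $s,p$, then*
$$\beta_0^2+A|\beta|^2\le\liminf\ \varepsilon^{-2}\,\mathbf E_\varepsilon|\nabla F_\varepsilon|^2 .$$

*Proof.* Pass to a subsequence realising the lower limit, which we call $E$.

*Step 1: compactness.* By Proposition 3, $f_\varepsilon(\xi)$ is bounded in $L^{3/2}$, locally uniformly in $\xi$.

Join $o$ to $\zeta_\varepsilon(s,\ell)$ by the path $t\mapsto\zeta_\varepsilon(0,t\ell)$ followed by a slide. For bounded $\xi$ this path has length at most $C(|s|+\varepsilon)$. The cell $\mathcal C$ contains the closed ball of radius $r$ with probability at least $1-Cr$. Use (2.1) when the path is free, and (3.4) with Hölder's inequality otherwise. For $r\le1$ this gives
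$$\limsup_{\varepsilon\to0}\ \sup_{|\xi|\le r}\mathbf E_\varepsilon|f_\varepsilon(\xi)|\le Cr^{1/3}. \tag{4.4}$$
The same argument with $\mathcal K=[0,\ell]$ gives, for every $\ell$,
$$\mathbf E_\varepsilon\big[|f_\varepsilon(0,\ell)|\,\mathbf 1\{\ell\in\mathcal C(\Pi_g)\}\big]\to0. \tag{4.5}$$

By (3.2), $f_\varepsilon(\xi')-f_\varepsilon(\xi)$ equals $f_\varepsilon(\xi^{-1}\xi'+o(1))$ evaluated at $gg_\varepsilon(\xi)$. Estimate (4.4) also holds for the translated densities. So the maps $f_\varepsilon$ are asymptotically equicontinuous in $L^1$.

Under $\mathbf E_\varepsilon$ the process $\Pi_g$ has the law of $\Pi$. The conditional expectations $\mathbf E_\varepsilon[f_\varepsilon(\xi)\mid\Pi_g]$ therefore belong to one fixed space $L^{3/2}$. By a diagonal argument and equicontinuity, along a subsequence they converge weakly for every $\xi$. The limit $f(\xi)$ is continuous in $L^1$.

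*Step 2: the limit is a tube cocycle.* Property 2 follows from (4.5). For property 1, let $\Lambda(\Pi)=\exp(-\sum_\Pi\psi)$, with $\psi$ as in Proposition 4(b). Then
$$\begin{aligned}\mathbf E_\varepsilon\big[(f_\varepsilon(\xi\xi')-f_\varepsilon(\xi))\,\Lambda(\theta_\xi\Pi_g)\big]&=\mathbf E_\varepsilon\big[f_\varepsilon(\xi')(gg_\varepsilon(\xi))\,\Lambda(\Pi_{gg_\varepsilon(\xi)})\big]+o(1)\\&=\mathbf E_\varepsilon\big[f_\varepsilon(\xi')\,\Lambda(\Pi_g)\big]+o(1).\end{aligned}$$
The first equality uses (3.2), equicontinuity, Proposition 4(b) and the $L^{3/2}$ bound. The second uses right invariance, (4.3) and Proposition 3. The functions $\Lambda$ span a dense subspace of $L^3$, so property 1 follows.

Finally, since sliding is free,
$$f_\varepsilon(s,0,0)^2\le s^2\varepsilon^{-2}\int_0^1|\nabla F_\varepsilon(g\mathsf S_{ts})|^2dt.$$
By (4.3) and weak lower semicontinuity, $W(f)\le E$. The mean of $f$ is $\beta_0s+\langle\beta,p\rangle$, and (4.2) concludes the proof. ∎

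**Proposition 9.** *If $F_\varepsilon\in\mathcal H$ and $\mathbf EF_\varepsilon\to\Phi$ weakly in $L^2(M)$, then $\mathcal E_0(\Phi)\le\liminf\mathcal E_\varepsilon(F_\varepsilon)$.*

*Proof.* Use the coordinates $(\varepsilon x,r)$ on $G$. We may assume that the lower limit is a finite limit $E$, and that the measures $\varepsilon^{-2}\mathbf E|\nabla F_\varepsilon|^2d\mu_\varepsilon$ converge vaguely to a measure $\pi$ of mass at most $E$.

Let $\mathsf X_0=(re)\cdot\nabla_x$. For $1\le j\le m$, let $\mathsf X_j$ be the left-invariant field which rotates $e$ towards the $j$th transverse axis. On lifted functions, $\sum_{j\ge1}(\mathsf X_j\Phi)^2=|\nabla_u\Phi|^2$.

Take a probability density $\varphi\in C_c^\infty(G)$, and put $\varphi_\varepsilon(x,r)=\varphi(\varepsilon x,r)$ and $\mu'_\varepsilon=\mu_\varepsilon$. Moving the difference operator onto $\varphi_\varepsilon$ gives, in the sense of distributions,
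$$\mathbf E_\varepsilon f_\varepsilon(s,0,0)\to s\langle\mathsf X_0\Phi,\varphi\rangle,\qquad\mathbf E_\varepsilon f_\varepsilon(0,0,p)\to\sum_{j\ge1}p_j\langle\mathsf X_j\Phi,\varphi\rangle. \tag{4.6}$$
By Lemma 8,
$$\langle\mathsf X_0\Phi,\varphi\rangle^2+A\sum_{j\ge1}\langle\mathsf X_j\Phi,\varphi\rangle^2\le\int\varphi\,d\pi.$$
Apply this to $\varphi(\cdot\,g_0^{-1})$ and integrate over $g_0$. We obtain $\mathcal E_0(\Phi_\varphi)\le E$ for the convolution $\Phi_\varphi(g_0)=\int\Phi(gg_0)\varphi(g)\,dg$. Now let $\varphi$ concentrate at the identity and use lower semicontinuity. ∎

Applied to the functions $F^0$ of Proposition 5, this shows that $A<\infty$.

### 4.3. The upper bound

We approximate a cocycle in a large box, transfer it to the true obstacles, and patch the boxes together. Write $\|\cdot\|_{k,R}$ for the $L^k$ norm under the product of $\mathbf P$ and the uniform probability on $Q_R$.

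**Lemma 10.** *Let $f$ be a tube cocycle with mean $p_1$. There are random tube functions $f_R$ such that, as $R\to\infty$ and uniformly for bounded $\beta_0,\beta_1$,*
$$\|f_R-p_1\|_{4,R}=o(R),\qquad\|\beta_0+\beta_1\partial_sf_R\|_{2,R}^2\le\beta_0^2+\beta_1^2W(f)+o(1).$$

*Proof.* Choose a jointly measurable version of $f$. Its difference quotients in $s$ are centred and have variance at most $W(f)$. Hence $\partial_sf$ exists in $L^2_{\rm loc}$, is centred, and satisfies $\|\partial_sf\|_{2,R}^2\le W(f)$. By properties 1 and 2, $f(s,\ell)=f(s,\ell')$ almost surely when $\ell,\ell'$ lie in the same cell of $\mathcal M_s$. By Fubini's theorem, $f$ is almost surely a tube function.

The function $q(\xi)=\mathbf E|f(\xi)-p_1|$ is subadditive and locally bounded. Consider the one-parameter subgroups given by the $s$-axis and the $p_j$-axes. Each sends almost every triple $(s,\nu,\rho)$ to infinity, so its action on $\Pi$ is mixing. By the mean ergodic theorem, $q$ is sublinear along these subgroups. Moreover
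$$(s,a,p)=(0,a,0)(0,0,p)(s,0,0),$$
$$(0,a,0)=(R,0,0)(0,0,-a/R)(-R,0,0)(0,0,a/R).$$
So every point of $Q_R$ is a product of boundedly many elements of these subgroups, with parameters at most $R$. With Lemma 6 we obtain
$$e_R:=\sup_{Q_R}\mathbf E|f-\bar p_1|=o(R).$$

Let $K_R=\sqrt{R(1+e_R)}=o(R)$, and let $f_R-\bar p_1$ be the truncation of $f-\bar p_1$ at $\pm K_R$. This defines a tube function satisfying the first estimate. We have $\partial_sf_R=\partial_sf$ outside a set of probability at most $e_R/K_R\to0$ in $\Omega\times Q_R$. On that set $\partial_sf_R=\partial_s\bar p_1$, which is bounded in $L^4$. The second estimate follows. ∎

**Lemma 11.** *Fix $R$ and let $f$ be a tube function depending measurably on $\Pi$. On events of probability tending to one as $\varepsilon\to0$, there are functions $f^\varepsilon$ on $Q_R$ such that:*

(a) *near each interior point $\xi$ with $\zeta_\varepsilon(\xi)\in O$, $f^\varepsilon$ agrees almost everywhere with an $H^1$ function of $s$ alone;*

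(b) *in probability, $f^\varepsilon\to f$ in $L^4(Q_R)$ and $\partial_sf^\varepsilon\to\partial_sf$ in $L^2(Q_R)$, the latter also in $L^4(Q_R)$ if $\partial_sf$ is locally bounded;*

(c) *if $0\le f\le1$, or if $f$ vanishes near $\partial Q_R$, then $f^\varepsilon$ has the same property.*

*Proof.* Write the interior of $Q_{2R}$ as $J\times B$, with $B\subset\mathbb R^{2m}$ convex, and take $I$ from Proposition 4(a). The hyperplanes $H_i$, $i\in I$, cut $B$ into open cells $C_\sigma$, indexed by a set $\Sigma\subset\{\pm1\}^I$ of sign vectors. No other hyperplane meeting $B$ is active at a point of $J$. Hence $f(s,\ell)=f_\sigma(s)$ on $J\times C_\sigma$, with $f_\sigma\in H^1(J)$, and
$$f_\sigma(s)=f_{\sigma'}(s)\quad\text{if }\sigma,\sigma'\text{ agree on the indices active at }s. \tag{4.7}$$
This holds at first for almost every $s$. The points $s_i\pm\frac12$ are almost surely distinct, so the active set at any $s$ equals the active set immediately to one side of $s$. By continuity, (4.7) holds for every $s\in J$.

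Let $\sigma^\varepsilon(\ell)=(\operatorname{sign}\gamma_i^\varepsilon(\ell))_{i\in I}$, which has no zero entry for almost every $\ell$. We claim that, for small $\varepsilon$ and uniformly over such $\ell$ in the projection of $Q_R$,
$$\sigma^\varepsilon(\ell)\in\Sigma,\qquad\operatorname{dist}(\ell,C_{\sigma^\varepsilon(\ell)})=o(1). \tag{4.8}$$
Indeed, suppose that $\varepsilon_k\to0$, $\ell_k\to\ell$ and $\sigma^{\varepsilon_k}(\ell_k)=\sigma$. Then $\sigma_i\gamma_i(\ell)\ge0$ for all $i$. Almost surely, hyperplanes $H_i$ with a common point have linearly independent normals, because the $\rho_i$ have a joint density. Thus $C_\sigma$ is nonempty and has $\ell$ in its closure. Compactness gives (4.8).

Let $\delta=\sqrt\varepsilon$. Define a continuous nondecreasing map $\tau:\mathbb R\to\mathbb R$ as follows. For each point $t=s_i\pm\frac12$, $i\in I$, it equals $t$ on $[t-\delta,t+\delta]$. It is the identity at distance at least $\sqrt\delta$ from these points, and it is affine in between. Put
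$$f^\varepsilon(s,\ell)=f_{\sigma^\varepsilon(\ell)}(\tau(s)).$$
For small $\varepsilon$ we have $\tau'\le2$, and $\tau$ differs from the identity only on intervals of vanishing total length. Also, $\sigma^\varepsilon$ converges almost everywhere to the sign vector of the $\gamma_i$. This gives (b), and (4.8) gives (c).

For (a), let $\zeta_\varepsilon(s,\ell)\in O$. If $\gamma_i^\varepsilon(\ell)=0$, Proposition 4(a) implies $|s-s_i|>\frac12-\frac\delta2$ for small $\varepsilon$. Then $i$ is inactive at $\tau(s')$ for all $s'$ near $s$. The remaining signs are constant near $\ell$. By (4.7), all sign vectors occurring near $\ell$ give the same function of $s'$. ∎

**Proposition 12.** *For $\Phi\in C_c^\infty(M)$ there are $F_\varepsilon\in\mathcal H$ with $\|F_\varepsilon-\Phi^\varepsilon\|_{L^2(\mathbf P\otimes\mu_\varepsilon)}\to0$ and $\limsup\mathcal E_\varepsilon(F_\varepsilon)\le\mathcal E_0(\Phi)$.*

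*Proof.* Fix $\delta>0$ and a tube cocycle $f$ with mean $p_1$ and $W(f)\le A+\delta$. Constants may now depend on $\Phi$.

*Step 1: a cut-off adapted to the cells.* Choose a smooth $\Psi$ with values in $[0,1]$, supported in the interior of $Q_1$, such that $\|1-\Psi\|_{4,1}\le\delta$. Then
$$\psi=\Psi(s/R,\ \bar a/R^2,\ \bar p/R)$$
is a tube function. By Lemma 6, for large $R$,
$$\|1-\psi\|_{4,R}\le2\delta,\qquad\|\partial_s\psi\|_{4,R}\le C_\Psi/R,$$
and $\psi$ vanishes near $\partial Q_R$ with probability at least $1-\delta^4$.

Apply Lemma 11 to $\psi$ and $f_R$. Let $\mathcal G$ be the event that $\psi^\varepsilon$ and $f_R^\varepsilon$ are defined, that $\psi^\varepsilon$ vanishes near $\partial Q_R$, and that all the errors in Lemma 11(b) are at most $1/R$. For small $\varepsilon$ it has probability at least $1-2\delta^4$. Outside $\mathcal G$ set $\psi^\varepsilon=0$ and $f_R^\varepsilon=f_R$.

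*Step 2: modification in one box.* For $z=(x,u)$ choose measurably a frame $g_z$ with $g_zo=z$ and with first transverse axis parallel to $\nabla_u\Phi(\varepsilon x,u)$. On $Q_R$,
$$\Phi^\varepsilon(g_z\zeta_\varepsilon(\xi))=\Phi^\varepsilon(z)+\varepsilon(\beta_0s+\beta_1p_1)+O_R(\varepsilon^2),$$
where $\beta_0=u\cdot\nabla_x\Phi$ and $|\beta_1|=|\nabla_u\Phi|$, both evaluated at $(\varepsilon x,u)$.

Build $\psi^\varepsilon$ and $f_R^\varepsilon$ from $g_z^{-1}\omega$, and regard them as functions on $B_z=g_z\zeta_\varepsilon(Q_R)$. With $F^0$ from Proposition 5, put
$$L_z=\Phi^\varepsilon(z)+\varepsilon(\beta_0s+\beta_1f_R^\varepsilon),\qquad h_z=\psi^\varepsilon(L_z-F^0),$$
and extend $h_z$ by zero. By Lemma 11(a), $h_z\in H^1_{\rm loc}(O)$, and
$$\nabla(F^0+h_z)=\psi^\varepsilon\nabla L_z+(1-\psi^\varepsilon)\nabla F^0+(L_z-F^0)\nabla\psi^\varepsilon .$$
Locally $L_z$ and $\psi^\varepsilon$ depend only on $s$, and $|\nabla s|=1+O_R(\varepsilon^2)$. By Hölder's inequality and Proposition 5, the quantity $\varepsilon^{-1}\|\nabla(F^0+h_z)\|_{2,R}$ is at most $1+O_R(\varepsilon)$ times
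$$\|\beta_0+\beta_1\partial_sf_R^\varepsilon\|_{2,R}+C\|1-\psi^\varepsilon\|_{4,R}+C\big(1+\|f_R^\varepsilon-p_1\|_{4,R}\big)\|\partial_s\psi^\varepsilon\|_{4,R}.$$
By Lemma 10 and Step 1, for small $\varepsilon$ and uniformly in $z$, this sum is at most
$$\big(\beta_0^2+(A+\delta)\beta_1^2\big)^{1/2}+C\delta+o_{R\to\infty}(1). \tag{4.9}$$
Also $\|h_z\|_{2,R}=O_R(\varepsilon)$, so $h_z\in\mathcal H$. Both $F^0$ and $h_z$ vanish on $B_z$ unless $(\varepsilon x,u)$ lies in a fixed compact set.

*Step 3: averaging over boxes.* The set $B_z$ does not depend on the choice of frame. By unimodularity, $\int\mathbf 1\{z'\in B_z\}\,dz=|B_o|$ for every $z'$. Define
$$F_\varepsilon=F^0+|B_o|^{-1}\int h_z\,dz.$$
Then $\nabla F_\varepsilon(z')$ is the average of $\nabla(F^0+h_z)(z')$ over the boxes containing $z'$. Jensen's inequality gives
$$\mathcal E_\varepsilon(F_\varepsilon)\le(1+O_R(\varepsilon^2))\int\varepsilon^{-2}\|\nabla(F^0+h_z)\|_{2,R}^2\,\mu_\varepsilon(dz).$$
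In the same way $\|F_\varepsilon-\Phi^\varepsilon\|=O_R(\varepsilon)$. Insert (4.9) and let $\varepsilon\to0$, then $R\to\infty$, then $\delta\to0$. A diagonal choice gives the result. ∎

**Corollary 13.** *We have $0<A<\infty$.*

*Proof.* Only positivity remains. Apply Proposition 3 to the functions of Proposition 12 and use (4.6). For $\Phi\in C_c^\infty(M)$ and nonnegative $\varphi\in C_c^\infty(G)$ we obtain
$$|\langle\mathsf X_1\Phi,\varphi\rangle|\le C\|\varphi\|_\infty\,|\operatorname{supp}\varphi|^{1/2}\,\mathcal E_0(\Phi)^{1/2}.$$
Choose $\Phi,\varphi$ so that the left side is nonzero, and dilate both by a factor $L$ in the variable $x$. The left side grows like $L^d$. If $A=0$, the right side is $O(L^{d-1})$, a contradiction. ∎

## 5. Convergence of the needle process

### 5.1. Proof of Theorem 1

We prove convergence of the finite-dimensional distributions and then tightness. Write $Z^\varepsilon_t=(\varepsilon X_{t/\varepsilon^2},U_{t/\varepsilon^2})$. By approximation in total variation, we may take $\varrho$ bounded with compact support.

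*Step 1: finite-dimensional distributions.* The space $C_c^\infty(M)$ is a core for $\mathcal E_0$. Indeed, convolution in $x$ commutes with $u\cdot\nabla_x$ and $\nabla_u$, and it maps the domain into $H^1(M)$. Thus $\mathcal E_0$ is the form of the limiting diffusion.

Let $\mathsf G_\varepsilon$ and $\mathsf G_0$ be the resolvents at $1$ of $\mathcal E_\varepsilon$ and $\mathcal E_0$. For $\Phi\in L^2(M)$, the function $F_\varepsilon=\mathsf G_\varepsilon\Phi$ minimises
$$J_\varepsilon(F)=\mathcal E_\varepsilon(F)+\|F\|^2-2\langle F,\Phi\rangle,$$
and $J_\varepsilon(F)-J_\varepsilon(F_\varepsilon)\ge\|F-F_\varepsilon\|^2$ for every $F$. Define $J_0$ in the same way.

The functions $\mathbf EF_\varepsilon$ are bounded in $L^2(M)$. Proposition 9, applied along weakly convergent subsequences, gives $\liminf J_\varepsilon(F_\varepsilon)\ge\min J_0$. By Proposition 12, for every $\Psi\in C_c^\infty(M)$,
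$$\limsup\|\Psi-F_\varepsilon\|^2\le J_0(\Psi)-\min J_0 .$$
Letting $\Psi$ tend to $\mathsf G_0\Phi$ in the form norm, we get $\|\mathsf G_\varepsilon\Phi-\mathsf G_0\Phi\|\to0$.

The resolvents are contractions and the limits are deterministic, so this convergence extends to polynomials in the resolvent. By the spectral theorem and Weierstrass approximation it extends to continuous functions of the resolvent, in particular to the semigroups. Now alternate semigroups with multiplications by functions in $C_c(M)$, and pair with $\varrho$. It follows that the finite-dimensional distributions given $\omega$ converge in probability.

*Step 2: tightness.* We use the Lyons–Zheng decomposition [9, §5.7]. Under the invariant measure, an increment of $F(Z)$, for $F\in H^1(O)$, is half the difference of a forward and a backward continuous martingale increment, each with bracket $2\int|\nabla F|^2(Z_r)\,dr$. By the Burkholder–Davis–Gundy inequality,
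$$\int E^\omega_z|F(Z_t)-F(Z_s)|^8\,dz\le C|t-s|^4\int_O|\nabla F|^8dz .$$
Let $\Phi$ be Lipschitz and supported in $\{|x|\le3L\}$, where $L\ge1$. Apply the inequality once to $\Phi^\varepsilon$ and once to $F^0$. By Proposition 5,
$$\int\mathbf E\,E^\omega_z|\Phi(Z^\varepsilon_t)-\Phi(Z^\varepsilon_s)|^8d\mu_\varepsilon\le CL^d\operatorname{Lip}(\Phi)^8\min\big\{\varepsilon^{-8}|t-s|^4,\ |t-s|^4+\varepsilon^8\big\}.$$
For $|t-s|\le1$ the minimum is at most $2|t-s|^2$, as one sees by comparing $|t-s|$ with $\varepsilon^4$.

Take for $\Phi$ uniformly Lipschitz functions equal to the coordinates of $x$ and $u$ on $\{|x|\le2L\}$. Restrict the left side to paths which start in $\{|x|\le L\}$ and move by at most $L$ up to time $\max(s,t)$. After averaging over $\omega$, the joint law of the distances between points of the path does not depend on the initial law, by invariance under $G$. Dividing by $L^d$ and letting $L\to\infty$, we obtain
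$$\mathbf E|Z_t^\varepsilon-Z^\varepsilon_s|^8\le C|t-s|^2,\qquad|t-s|\le1. \tag{5.1}$$

By Kolmogorov's criterion the averaged laws are tight. On a compact set of paths, every continuous functional is a uniform limit of continuous cylinder functions. Together with Step 1, this gives weak convergence in probability of the conditional laws. ∎

### 5.2. Proof of Theorem 2

For $d=2$ we have $G=M$. The lifted process $(X,\Theta)$ is associated with the same form on the universal covering group $\widetilde M=\mathbb R^2\times\mathbb R$, with coordinates $(x,\vartheta)$. Propositions 3 and 5, Lemma 8 and estimate (5.1) hold there with the same proofs; for (5.1) one cuts off in $\vartheta$ as well as in $x$. Put $S(t)=\mathbf E(\Theta_t-\Theta_0)^2$.

*Step 1: existence and upper bound.* Fix a nonzero $\Phi\in C_c^\infty(\widetilde M)$ and set
$$\Phi_L(x,\vartheta)=L\,\Phi(x/L^2,\vartheta/L),\qquad\mu^L=L^{-5}dz,\qquad K=\int(\partial_\vartheta\Phi)^2dz>0.$$
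For $h=(y,\phi)\in\widetilde M$, the integral $\int(\Delta_h\Phi_L)^2d\mu^L$ is at most $C(|y|^2+\phi^2)$ and tends to $K\phi^2$ as $L\to\infty$. The averaged law of $Z_0^{-1}Z_t$ does not depend on the initial law, and it has finite second moments by (5.1). So, for fixed $n$ and $t$,
$$2\,\mathbf E\langle\Phi_L,(1-P_t)\Phi_L\rangle_{\mu^L}\to K\,S(t). \tag{5.2}$$

The left side is concave in $t$, by the spectral theorem. Hence $S$ is concave, and $S(t)/(2t)$ decreases to a limit $D_{\rm rot}(n)$. Winding is a continuous functional of the path, so Theorem 1 and the uniform integrability supplied by (5.1) give $S(n^2)\to2A$. Therefore
$$\limsup n^2D_{\rm rot}(n)\le\lim S(n^2)/2=A.$$

*Step 2: lower bound.* Choose $t=t(n)$ such that $S(2t)/(4t)\le D_{\rm rot}(n)+\varepsilon^3$, and let $F=P_t\Phi_L$. The spectral theorem gives
$$\int|\nabla F|^2d\mu^L\le\frac1{2t}\langle\Phi_L,(1-P_{2t})\Phi_L\rangle_{\mu^L},\qquad\|F-\Phi_L\|^2_{\mu^L}\le\langle\Phi_L,(1-P_t)\Phi_L\rangle_{\mu^L}.$$
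By (5.2), we can take $L=L(n)$ so large that
$$\mathbf E\int|\nabla F|^2d\mu^L\le K\big(D_{\rm rot}(n)+2\varepsilon^3\big),\qquad1+\mathbf E\|F-\Phi_L\|_{\mu^L}\le\varepsilon^2L .$$

Pass to a subsequence realising $\liminf n^2D_{\rm rot}(n)$. In the coordinates $(x/L^2,\vartheta/L)$, we may assume that $\varepsilon^{-2}\mathbf E|\nabla F|^2d\mu^L$ converges vaguely to a measure $\pi$ of mass at most $K\liminf n^2D_{\rm rot}(n)$.

Let $\varphi\in C_c^\infty(\widetilde M)$ be a probability density. Apply Lemma 8 with $\mu'_\varepsilon=\mu^L$ and $\varphi_\varepsilon(x,\vartheta)=\varphi(x/L^2,\vartheta/L)$. Moving the difference operator onto $\varphi_\varepsilon$ shows that $F-\Phi_L$ contributes $O(\varepsilon)$ to $\mathbf E_\varepsilon f_\varepsilon(\xi)$. Thus $\beta_0=0$ and $\beta=\int\varphi\,\partial_\vartheta\Phi$, and
$$A\Big(\int\varphi\,\partial_\vartheta\Phi\Big)^2\le\int\varphi\,d\pi .$$
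Integrate this over the translates of $\varphi$ in $\mathbb R^3$ and let $\varphi$ concentrate at $0$. We get $AK\le\pi(\widetilde M)$, hence $A\le\liminf n^2D_{\rm rot}(n)$. ∎

**Remark (The constant as a conductivity).** As $s$ varies, the cells of $\mathcal M_s$ split and merge, and so trace out a random metric graph. Tube functions are functions on this graph, and $\int(\partial_sf)^2d\xi$ is their energy when each edge is weighted by the volume of its cell. Thus $A_d$ is the effective conductivity of the graph in the direction $p_1$. We do not know its value in closed form.

**Remark (Other models).** The results concern frozen obstacles and a needle of zero thickness. If the obstacles also diffuse, their motion contributes to the energy of the test functions, and Proposition 5 no longer suffices. If the needle has thickness of order $1/\lambda$, sliding can be blocked, and Proposition 3 would have to be replaced by a percolation estimate.
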